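# Tare: Weighted Urns for Full Indifferentiability of the Sum of Permutations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The XOR of two public $n$-bit permutations is a standard way to build a public random function. Its indifferentiability was claimed to hold up to about $2^n$ queries, but the proof was flawed and its simulator has been attacked. The best valid bound is about $2^{2n/3}$. We present Tare, a simulator against which every adaptive $q$-query distinguisher has advantage $O(nq/2^n)$. This gives $n-\log_2 n-O(1)$ bits of security, and no simulator achieves more than $n$. Tare takes constant expected time per query. The analysis uses *delayed sampling*: values that the distinguisher has not seen stay in *urns*, and we maintain an invariant about their distribution. The urns are biased in both the real and the ideal world, and Tare weights its choices so that the two biases agree.

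## 1 Introduction

Much of symmetric cryptography is built from public permutations, while many security proofs assume a public random function. *Indifferentiability* [MRH04, CDMP05] connects the two settings. If a construction is indifferentiable from a random function, then it can replace that function in any single-stage security game [RSS11].

One of the simplest candidates is the *sum of permutations* $F(x)=\pi_0(x)\oplus\pi_1(x)$. Figure 1 shows its security game. We must exhibit a simulator $S$ that makes the two worlds hard to distinguish. The simulator may query the random function $R$, but it does not see the distinguisher's own queries to $R$.

| Query | Real world | Ideal world |
|---|---|---|
| construction, $x$ | $\pi_0(x)\oplus\pi_1(x)$ | $R(x)$ |
| forward, $(i,x)$ | $\pi_i(x)$ | answered by $S^R$ |
| inverse, $(i,y)$ | $\pi_i^{-1}(y)$ | answered by $S^R$ |

*Figure 1. The indifferentiability game.*

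How many queries does the construction withstand? With secret permutations the answer is about $2^n$ [Pat08, DHT17]. With public permutations, Mandal, Patarin and Nachef [MPN10] stated $2n/3$-bit security. Mennink and Preneel [MP15] found a flaw and gave a new argument, and Bhattacharya and Nandi [BN18] then claimed $n$ bits. Gunsing [Gun22] observed that a technique used in these works applies only to a weaker, sequential notion. Finally, Gunsing, Bhaumik, Jha, Mennink and Shen [GBJMS23] found two more errors in the $n$-bit proof, attacked its simulator with $2^{5n/6}$ queries, and proved $(2n/3-\log_2 n)$-bit security. To our knowledge theirs is the best bound to date.

A proof of full security faces *three main challenges*:

1. Inverse queries let the distinguisher give the used permutation outputs any additive structure it likes.
2. Construction queries constrain permutation values that nobody has seen, and the simulator does not know these constraints.
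3. The simulator's own search for preimages biases the part of $R$ that the distinguisher has yet to see.

Existing techniques fall into two groups. Those for *secret* permutations reach $2^n$ queries but do not have to simulate anything. Those for *public* permutations treat unseen values of $R$ as nearly uniform, which fails beyond $2^{3n/4}$ queries [GBJMS23].

We take our approach from Elton [LAHTB26], a program logic for adversarial probabilistic programs. Elton postpones a random choice, records its possible outcomes in an *urn*, and resolves the urn only as far as the adversary's actions require. An invariant can then describe how a hidden value is distributed. We apply this idea to both worlds of Figure 1. Elton's urns are uniform and independent, whereas ours are weighted or coupled, so we work directly with probabilities and use no theorem of the logic.

**Contributions.** We provide:

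- A proof that the sum of two permutations is indifferentiable from a random function with advantage $O(nq/2^n)$, with no restriction on the order of queries (Theorem 5.1).
- A simulator that solves a nonlinear system with $3\cdot2^n$ unknowns implicitly, at constant expected cost per query.
- The same bound for sums of more permutations and for the dual of encrypted Davies–Meyer.

**Outline.** Section 2 explains the ideas informally and Section 3 fixes notation. Section 4 defines Tare. Section 5 states the security theorem and proves two general rules, and Section 6 gives applications. Section 7 proves the theorem. Sections 8 and 9 discuss related work and limitations.

## 2 Key Ideas

This section is motivation, and no proof depends on it. From now on $N=2^n$, $G=\{0,1\}^n$, and addition in $G$ is XOR.

### 2.1 Basics of the Uniform Simulator

The natural simulator keeps a table of triples $(x,y_0,y_1)$ with $y_0+y_1=R(x)$. On a forward query it splits $R(x)$ uniformly into two unused values. On an inverse query $(0,y)$ it tries random unused points $x$ until $y+R(x)$ is not yet an output of $\pi_1$.

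### 2.2 Limitations of the Uniform Simulator

Let $L\subseteq G$ be a subspace of size $q$, and suppose the distinguisher inverts both permutations on all of $L$. Ignore the unstructured table entries. A sum in $L$ now has $N-q$ available splittings, while any other sum has $N-2q$. So in the real world, a new value $F(x)$ falls in $L$ more often than it should, by a factor of about $1+q/N$. Another $q$ samples detect this once $q\approx N^{3/4}$.

The ideal world has a similar bias, because rejected candidates remain among the unused points. Comparing either world with uniform sampling therefore fails. Moreover, the simulator draws its later candidates from this biased pool, and the uniform simulator does nothing to compensate.

### 2.3 Solution with Tare

In the real world, a construction query reveals only the sum $\pi_0(x)+\pi_1(x)$. We delay the choice of the two summands. They remain in two urns of unused outputs, which all such queries share. We show that the probabilities with which outputs are still available nearly satisfy a *balance equation*.

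That equation involves the construction queries, which the simulator cannot see. However, the histogram of all $N$ values of $F$ has only small Fourier coefficients. Up to a small error, the histogram of the hidden part of $F$ is thus the constant function minus the histogram of the table. Tare solves the balance equation for this estimate and weights its choices accordingly.

In the ideal world, we do not reveal which candidates were rejected. We reveal only how long the search took, measured by an exponential clock. This resolves each unseen $R(x)$ partially: its urn is reweighted, but the urns stay independent.

The invariant says that the real and ideal laws of an unseen value are close. We show that each query moves both laws in nearly the same direction on average.

## 3 Preliminaries

For $f,g:G\to\mathbb R$, write $\langle f\rangle=N^{-1}\sum_y f(y)$ and $\|f\|_p=\langle|f|^p\rangle^{1/p}$, and let
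$$(f*g)(z)=N^{-1}\sum_y f(y)g(y+z).$$
A *density* is a nonnegative function of mean $1$. For a character $\chi$ of $G$, let $\hat f(\chi)=\langle f\chi\rangle$. Put $\|f\|_A=\sum_\chi|\hat f(\chi)|$ and $\|f\|_U=\max_\chi|\hat f(\chi)|$. We use the standard inequalities
$$\|f*g\|_p\le\|f\|_p\|g\|_1,\qquad \|f*g\|_A\le\|f\|_2\|g\|_2,\qquad \|f*g\|_2\le\|f\|_2\|g\|_U,$$
$$\|f\|_\infty\le\|f\|_A,\qquad \|fg\|_A\le\|f\|_A\|g\|_A,\qquad \|fg\|_U\le\|f\|_U\|g\|_A.$$

For distributions $P,Q$, let $\chi^2(P\|Q)=\sum(P-Q)^2/Q$. We use the chain rule for the Kullback–Leibler divergence $\mathrm{KL}$, the bound $\mathrm{KL}\le\chi^2$, and Pinsker's inequality $\mathrm{TV}\le\sqrt{\mathrm{KL}/2}$.

In Figure 1, $\pi_0,\pi_1$ are independent uniform permutations of $G$, and $R:G\to G$ is a uniform function. The *advantage* of a computationally unbounded distinguisher is the absolute difference between its acceptance probabilities in the two worlds.

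We fix $\delta=2^{-10}$. The notations $O(\cdot)$, $\Theta(\cdot)$ and $\lesssim$ hide absolute constants. An *operation* is an arithmetic step on $O(n)$-bit words, a uniform draw from a range of such words, a dictionary access, or a call to $R$.

## 4 The Tare Simulator

### 4.1 Code

The state is a table of $t$ triples $(x,y_0,y_1)$, with distinct values in each column. Let $X,Y_0,Y_1$ be the sets of values in the three columns. For each entry put $y_2=y_0+y_1$, and let $T_i(y)$ count the entries with $y_i=y$. Thus $T_0$ and $T_1$ are the indicators of $Y_0$ and $Y_1$, and each $T_i$ has mean $\varepsilon=t/N$. Tare aborts rather than let $\varepsilon$ exceed $\delta^2$.

Tare uses weights $1+u_i$, where $u_0,u_1,u_2:G\to\mathbb R$ solve
$$u_i=-(1+u_i)(g_j*g_k)-u_i\big(\langle g_j\rangle+\langle g_k\rangle\big),\qquad g_i=u_i-T_i-T_iu_i, \tag{1}$$
for $\{i,j,k\}=\{0,1,2\}$. It never computes these functions. It only samples unbiased estimates of their values.

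Substituting for the $g$'s expands the right side of (1) into $24$ terms. The value of each term at a point $y$ has the form
$$\pm\,\omega\cdot\mathbb E\Big[B\prod_{r=1}^{d}u_{i_r}(v_r)\Big],\qquad 0\le d\le3,$$
where the bit $B$ and the points $v_r$ can be sampled in $O(1)$ operations:

- If the term contains no $T$, its average is over a uniform point of $G$. Here $\omega=1$, $B=1$ and $d\ge2$.
- Otherwise, let $T_m$ be its $T$-factor of largest index. We use $\langle T_m\phi\rangle=\varepsilon\,\mathbb E[\phi(v)]$, where $v$ is the value $y_m$ of a uniform table entry, so $\omega=\varepsilon$. A second $T$-factor is an indicator and supplies $B$. If there is none, $B=1$.

For example, $u_0\cdot((T_1u_1)*T_2)$ has value $\varepsilon\,\mathbb E[T_1(y+v)\,u_0(y)\,u_1(y+v)]$ at $y$.

In both cases $\omega\delta^{d-1}\le\delta$. The selection probabilities in Figure 2 therefore sum to at most $24\delta<1/40$.

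```
Coin(i,y):
  select at most one term of (1), each with probability ω·δ^(d-1)
  if none is selected, return 0
  sample (B, v_1..v_d) for the selected term at y
  return ± B · Coin(i_1,v_1) ··· Coin(i_d,v_d)

Keep(i,y):
  s ← Coin(i,y); return true with probability (1+δs)/2

Forward(x):
  z ← R(x)
  repeat y ← G
  until y ∉ Y_0, y+z ∉ Y_1, Keep(0,y) and Keep(1,y+z)
  add (x, y, y+z) to the table

Inverse(i,y):
  repeat x ← G; z ← R(x)
  until x ∉ X, y+z ∉ Y_(1-i), Keep(1-i,y+z) and Keep(2,z)
  add the entry for x with y_i = y and y_(1-i) = y+z
```

*Figure 2. Tare. Every call uses fresh randomness.*

Tare answers each query from its table, first calling `Forward` or `Inverse` if the entry is missing. It also aborts if one query needs more than $6n$ loop iterations or more than $24n$ calls to `Coin`. We call these two limits the *caps*.

### 4.2 Semantics

We describe Tare without its caps, and account for them in Lemma 4.3.

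A call to `Coin` makes at most $72\delta<1$ direct recursive calls in expectation. Hence it terminates almost surely, at expected cost $O(1)$. Define $u_i(y)=\delta\,\mathbb E[\mathtt{Coin}(i,y)]$. Then $|u_i|\le\delta$, and conditioning on the selected term shows that these functions satisfy (1). With $w_i=1+u_i$, the test `Keep`$(i,y)$ succeeds with probability $w_i(y)/2$.

**Definition 4.1.** A *profile* for the table is a pair $a=(a_0,a_1)$ of densities with $a_i=0$ on $Y_i$ and $|a_i-1|\le3\delta$ elsewhere. Put $c_a=a_0*a_1$. For $h:G\to\mathbb R$ and $i\in\{0,1\}$, the *defect* of $a$ is the function
$$\mathrm{def}_i(a,h)=a_i\cdot\big(a_{1-i}*(h/c_a)\big)-(1-T_i).$$

Every profile has $\|a_i-1\|_2\le4\delta$ and $c_a=1+(a_0-1)*(a_1-1)$. By a geometric series, both $c_a-1$ and $1/c_a-1$ satisfy
$$\|\cdot\|_A\le 2\,\|a_0-1\|_2\,\|a_1-1\|_2\le32\delta^2. \tag{2}$$

**Lemma 4.2 (Balance).** *Let $f_i=(1-T_i)w_i$, and let $b_i=f_i/\langle f_i\rangle$ for $i\in\{0,1\}$. Then $b$ is a profile, $w_2$ is proportional to $1/c_b$, and $\mathrm{def}_i(b,1-T_2)=0$.*

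*Proof.* For $i\in\{0,1\}$ we have $(1-\delta^2)(1-\delta)\le\langle f_i\rangle\le1+\delta$, so $b$ is a profile.

Put $\kappa_i=1+\langle g_j\rangle+\langle g_k\rangle$. Since $f_i=1+g_i$, we have $f_j*f_k=\kappa_i+g_j*g_k$. Equation (1) therefore says that $w_i\cdot(f_j*f_k)=\kappa_i$.

The case $i=2$ gives $w_2\propto1/c_b$, and so $f_2\propto(1-T_2)/c_b$. The other two cases then give
$$b_i\cdot\big(b_{1-i}*((1-T_2)/c_b)\big)=K_i(1-T_i)$$
for constants $K_i$. For any $\phi$ we have $\langle b_i\cdot(b_{1-i}*\phi)\rangle=\langle c_b\phi\rangle$. Taking means yields $1-\varepsilon=K_i(1-\varepsilon)$, so $K_i=1$. ∎

It follows that `Forward` chooses $y$ with density
$$b_0(y)\,b_1(y+z)/c_b(z). \tag{3}$$
An iteration of `Inverse`$(i,y)$ accepts a candidate $x\notin X$ with probability $\lambda(R(x))$, where
$$\lambda(z)=\tfrac14 f_{1-i}(y+z)\,w_2(z)\ \propto\ b_{1-i}(y+z)/c_b(z). \tag{4}$$
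The function $\lambda$ vanishes on $y+Y_{1-i}$. Elsewhere it lies between $(1-\delta)^2/4$ and $(1+\delta)^2/4$.

**Lemma 4.3 (Cost).** *Per query, Tare makes at most $6n$ calls to $R$ and $O(n)$ operations, and $O(1)$ operations in expectation. Over $1\le q\le\delta^2N$ queries, it aborts with probability at most $3q/N$.*

*Proof.* The worst-case bounds come from the caps. Call $R$ *spread* if $|R^{-1}(S)|\le N/3$ whenever $|S|\le\delta^2N$. By a union bound over $S$ and its preimage, $R$ fails to be spread with probability at most $4^N\delta^{2N/3}\le2^{-N}$.

Fix a spread $R$. Each iteration of either loop succeeds with probability at least $(2/3-\delta^2)(1-\delta)^2/4\ge1/8$. This gives the expected cost. It also shows that a query exceeds $6n$ iterations with probability at most $(7/8)^{6n}\le1/N$.

The first $6n$ iterations make at most $12n$ top-level calls to `Coin`. If they make more than $24n$ calls in all, then at least $4n$ of the first $24n$ calls select a term. This has probability at most $\binom{24n}{4n}40^{-4n}\le(6e/40)^{4n}\le1/N$. The total abort probability is at most $2q/N+2^{-N}$. ∎

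## 5 Security

**Theorem 5.1 (Tare Indifferentiability).** *There is an absolute constant $C$ such that, for all $n$ and $q$, every distinguisher making at most $q$ queries in Figure 1 has advantage at most*
$$C\,\frac{nq}{2^n}$$
*when the simulator is Tare.*

Tare depends neither on the distinguisher nor on $q$. The query threshold is optimal up to a factor $O(n)$. Indeed $\sum_xF(x)=0$ always holds, while $\sum_xR(x)=0$ has probability $1/N$, so $N$ construction queries defeat every simulator.

The proof, in Section 7, rests on two rules that do not mention the distinguisher.

### 5.1 Stability Rule

A profile with small defect is close to Tare's profile $b$. Write $\|a-b\|=\max_i\|a_i-b_i\|_2$.

**Lemma 5.2 (Stability).** *For every profile $a$,*
$$\|c_a-c_b\|_\infty\le\|a-b\|\le2\max_i\|\mathrm{def}_i(a,1-T_2)\|_2.$$

*Proof.* Let $d=\|a-b\|$. From
$$c_a-c_b=(a_0-b_0)*(a_1-1)+(b_0-1)*(a_1-b_1)$$
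we get $\|c_a-c_b\|_\infty\le8\delta d$, which gives the first inequality.

Put $k_a=(1-T_2)/c_a$ and $B_i^a=a_{1-i}*k_a$, and define $k_b$ and $B_i^b$ likewise. By (2) and $\|T_2\|_1\le\delta^2$, we have $\|k_a-1\|_1\le\delta$ and $\|k_a-k_b\|_1\le9\delta d$. Since $a_{1-i}-b_{1-i}$ has mean zero,
$$B_i^a-B_i^b=(a_{1-i}-b_{1-i})*(k_a-1)+b_{1-i}*(k_a-k_b).$$
Hence $\|B_i^a-B_i^b\|_2\le11\delta d$.

Outside $Y_i$, Lemma 4.2 gives $b_iB_i^b=1$, and so
$$a_i-b_i=b_i\cdot\big(\mathrm{def}_i(a,1-T_2)-a_i(B_i^a-B_i^b)\big).$$
On $Y_i$ both sides vanish. Thus $d\le1.01\max_i\|\mathrm{def}_i(a,1-T_2)\|_2+12\delta d$, which gives the second inequality. ∎

### 5.2 Urn Rule

An *urn system* $I$ has two urns $U_0,U_1\subseteq G$ and a finite set $\mathcal P$ of *pending points*, each with a prescribed sum $z_x\in G$. The urns lie in separate copies of $G$, and their elements are *balls*.

A *resolution* gives each pending point $x$ a pair $(y,y+z_x)\in U_0\times U_1$, using no ball twice. The *load* of $I$ is $(N-|U_0|)+(N-|U_1|)+2|\mathcal P|$. We write $I-v$ and $I-x$ for the deletion of a ball and of a point.

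Suppose the load is at most $N/10$. However the other points are resolved, a point has at least $0.9N$ pairs available. So resolutions exist, and in a uniform resolution a given point uses a given ball with probability at most $\beta=1/(0.9N)$. Let $\varphi_I(v)$ be the probability that ball $v$ is unused. Then $\varphi_I(v)\ge1-\beta|\mathcal P|\ge1/2$.

**Lemma 5.3 (Decorrelation).** *Let $D\ge1$, and suppose no sum is shared by more than $D$ pending points.*

*(a) If $v\ne v'$ are balls and $I-v'$ has load at most $N/10$, then $|\varphi_I(v)-\varphi_{I-v'}(v)|\le2D/N$.*

*(b) If $v$ is a ball, $x\in\mathcal P$, and $I$ has load at most $N/10$, then $|\varphi_I(v)-\varphi_{I-x}(v)|\le6D/N$.*

*Proof.* We use induction on $m=|\mathcal P|$. The case $m=0$ is trivial.

For (b), condition on the pair given to $x$. The other points then have a uniform resolution of $I-x$ with that pair deleted, and this system has the same load as $I$. If the pair avoids $v$, two uses of (a) for $m-1$ put the conditional probability that $v$ is unused within $4D/N$ of $\varphi_{I-x}(v)$. The pair contains $v$ with probability at most $\beta\le2D/N$. This proves (b) for $m$.

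For (a), let $J=I-v'$ and condition on which point, if any, uses $v'$. If none does, the resolution is uniform for $J$.

If $x$ uses $v'$, it also uses a determined partner ball $v_x$. The other points then have a uniform resolution of $J-x-v_x$. When $v_x\ne v$, part (a) for $m-1$ and part (b) for $m$ give
$$|\varphi_{J-x-v_x}(v)-\varphi_J(v)|\le8D/N.$$
At most $D$ points have $v_x=v$. Since $m\le N/20$,
$$|\varphi_I(v)-\varphi_J(v)|\le\beta\,(8mD/N+D)\le1.4\,\beta D\le2D/N.\qquad∎$$

## 6 Case Studies

### 6.1 Sums of More Permutations

**Corollary 6.1.** *For every $k\ge2$, the sum of $k$ independent public permutations is indifferentiable from a random function with advantage at most $Cnq/2^n$.*

*Proof.* The simulator samples $\pi_2,\dots,\pi_{k-1}$ lazily and runs Tare with the oracle $R'=R+\pi_2+\dots+\pi_{k-1}$. This oracle is uniform and independent of those permutations. A distinguisher for Figure 1 can reproduce both new worlds exactly, by sampling the extra permutations itself and adding them to its construction answers. ∎

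### 6.2 The Dual of Encrypted Davies–Meyer

Mennink and Neves [MN17] introduced the construction $x\mapsto\pi'(\pi(x))+\pi(x)$.

**Corollary 6.2.** *With $\pi,\pi'$ independent and public, this construction is indifferentiable from a random function with advantage at most $2Cnq/2^n$.*

*Proof.* The permutations $\pi_0=\pi$ and $\pi_1=\pi'\circ\pi$ are independent and uniform, and the construction is their sum. A query to $\pi'=\pi_1\circ\pi_0^{-1}$ or its inverse is answered by two queries in Figure 1. ∎

## 7 Model

We now prove Theorem 5.1. First we put the game in a normal form.

We may assume that the distinguisher is deterministic. We answer each forward or inverse query with the whole triple $(x,y_0,y_1)$, so both worlds have a table. We precede every forward query by the construction query at the same point, which at most doubles $q$. We drop queries whose answers have already been given, and pad with construction queries to exactly $q$.

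We may assume $1\le q\le\delta^2N$, since otherwise the theorem is trivial for large $C$. In particular $N\ge2^{20}$. Finally, we remove the caps at a cost of $3q/N$ (Lemma 4.3). A loop that never terminates is recorded as an answer $\bot$, which ends the game.

The *view* $V$ is the record of the interaction so far. A point outside $X$ is *pending* if its construction value $z_x$ has been asked, and *fresh* otherwise. There are $M\ge N-q$ fresh points. Each query is now one of the following:

- a construction query at a fresh point;
- a forward query at a pending point;
- an inverse query $(i,y)$ with $y\notin Y_i$, whose answer we write as $(x,z)$ with $z=y_0+y_1$.

A prime marks the value of a quantity after the next query.

### 7.1 Real World

A view defines an urn system $I$, with $U_i=G\setminus Y_i$ and the pending points just described. Its load is at most $2q$, so Lemma 5.3 applies with room to spare.

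Given $V$, the pair $(\pi_0,\pi_1)$ is uniform among the consistent pairs. Every resolution of $I$ extends to exactly $(M!)^2$ such pairs. We can therefore delay all hidden choices and make them in two stages:

1. Draw a uniform resolution of $I$.
2. Match the fresh points to the $M$ unused balls of each urn, by two independent uniform bijections.

Define $a_i=(N/M)\,\varphi_I$ on $U_i$, and $a_i=0$ on $Y_i$. Then $\langle a_i\rangle=1$, and $|a_i-1|\le2q/N$ on $U_i$. So $a$ is a profile, and
$$\|a_i-1\|_2^2\le2q/N. \tag{5}$$

Let $D$ be the largest number of pending points sharing a sum, or $1$ if none is pending. Put $\eta=D/N$. For nonnegative quantities, $A\approx B$ means that $A=\kappa B$ with both $\kappa=\Theta(1)$ and $|\kappa-1|\lesssim\eta$. This relation is preserved by sums, and by a bounded number of products and quotients.

For $x\notin X$, let $\mu_x(z)=\Pr[F(x)=z\mid V]$. This is a point mass when $x$ is pending. For every fresh $x$ it equals $\rho/N$, for a single density $\rho$.

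**Lemma 7.1 (Splitting).** *For all $x\notin X$ and $y,z\in G$,*
$$\Pr[\pi_0(x)=y,\ \pi_1(x)=y+z\mid V]\approx\mu_x(z)\,\frac{a_0(y)\,a_1(y+z)}{N\,c_a(z)}.$$
*Moreover $\rho\approx c_a$, and every possible next answer gives $\|\rho'-\rho\|_\infty\lesssim\eta$.*

*Proof.* Both sides vanish unless $y\in U_0$ and $y+z\in U_1$. In that case, by Lemma 5.3(a), both balls are unused with probability
$$\varphi_I(y)\,\varphi_{I-y}(y+z)\approx(M/N)^2a_0(y)\,a_1(y+z). \tag{6}$$

For fresh $x$, the probability in the lemma is (6) divided by $M^2$. Summing over $y$ gives $\rho\approx c_a$, and the formula follows.

For pending $x$, only $z=z_x$ matters. As a function of $y$, the probability in the lemma is proportional to the probability that both balls are unused in $I-x$. By both parts of Lemma 5.3, the latter is also $\approx$ the right side of (6). Normalizing over $y$ gives the formula.

One query adds or deletes at most one pending point, deletes at most two balls, and changes $M$ and $D$ by at most one. By Lemma 5.3, each $a_i$ changes by $O(\eta)$ at every ball that is not deleted. Thus $\|a_i'-a_i\|_1\lesssim\eta$, and so $\|c_{a'}-c_a\|_\infty\lesssim\eta$. Now apply $\rho\approx c_a$ before and after the query. ∎

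Next we compare $a$, which depends on the pending points, with $b$, which depends only on the table. Let $H(z)=|F^{-1}(z)|$, and define
$$\xi=\mathbb E[H\mid V]-1,\qquad h=\sum_{x\notin X}\mu_x=1-T_2+\xi,\qquad \sigma=\eta+\sqrt{q/N}\,\|\xi\|_U.$$

**Lemma 7.2 (Agreement).** *We have $\|a-b\|\lesssim\sigma$. After any fixed number of queries,*
$$\mathbb E[\eta^2]\lesssim n^2/N^2,\qquad \mathbb E[D\sigma^2]\lesssim n^2q/N^2.$$

*Proof.* Each $y\in U_i$ equals $\pi_i(x)$ for exactly one $x\notin X$. Summing Lemma 7.1 over $x$ and $z$ therefore gives $a_i\cdot(a_{1-i}*(h/c_a))\approx1$ on $U_i$. Hence $\|\mathrm{def}_i(a,h)\|_\infty\lesssim\eta$.

Replacing $h$ by $1-T_2$ changes the defect by $a_i\cdot(a_{1-i}*(\xi/c_a))$. Since $\langle\xi\rangle=0$,
$$a_{1-i}*(\xi/c_a)=\langle\xi\cdot(1/c_a-1)\rangle+(a_{1-i}-1)*(\xi/c_a).$$
By (2) and (5), the first term is $O(q/N)\,\|\xi\|_U$. The second has $2$-norm at most
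$$\|a_{1-i}-1\|_2\,\|\xi\|_U\,\|1/c_a\|_A\lesssim\sqrt{q/N}\,\|\xi\|_U.$$
Lemma 5.2 now gives $\|a-b\|\lesssim\sigma$.

For the moments, a union bound gives $\Pr[H(z)\ge k]\le\binom Nk\frac{(N-k)!}{N!}=1/k!$. So $\max H\le5n$ except with probability $N^{-3}$.

For a nontrivial character $\chi$ we have $N\hat H(\chi)=4W-N$, where $W$ counts the $x$ with $\chi(\pi_0(x))=\chi(\pi_1(x))=1$. The variable $W$ is hypergeometric with $N/2$ draws and mean $N/4$. Hoeffding's inequality for sampling without replacement [Hoe63] gives $\Pr[|W-N/4|\ge s]\le2e^{-4s^2/N}$. Taking $s=\sqrt{nN}$, we find that $\|H-1\|_U\le4\sqrt{n/N}$ except with probability $2N^{-3}$.

We always have $D\le\max H\le N$ and $\|H-1\|_U\le1$. Hence $\mathbb E[D^2]\lesssim n^2$. As $D\le q$, also $\mathbb E[D\eta^2]\lesssim n^2q/N^2$. Finally, $D$ is determined by $V$, so Jensen's inequality gives
$$\mathbb E\big[D\|\xi\|_U^2\big]\le\mathbb E\big[D\|H-1\|_U^2\big]\lesssim n^2/N.\qquad∎$$

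### 7.2 Ideal World

For the analysis only, let each iteration of `Inverse` last an independent exponential time of mean $1$. We add the total duration $\tau$ of each inverse query to the view. The distinguisher ignores these *clocks*.

Given $R$ and the past, the successful iterations for each $x\notin X$ form independent Poisson processes of rates $\lambda(R(x))/N$. So the query returns $x$ at time $\tau$ with probability density
$$\frac{\lambda(R(x))}{N}\exp\Big(-\frac\tau N\sum_{x'\notin X}\lambda(R(x'))\Big). \tag{7}$$

**Lemma 7.3 (Weighted Urns).** *Let $\lambda_r$ and $\tau_r$ be the acceptance functions and clocks of the inverse queries so far. Given a view without $\bot$, the values of $R$ at fresh points are independent, with common density*
$$\nu\ \propto\ \exp\Big(-\frac1N\sum_r\tau_r\lambda_r\Big).$$

*Proof.* The likelihood of the view given $R$ is a product over the queries. The factors for construction and forward queries involve no fresh point. A fresh point $x$ has always been outside $X$ and has never been returned. By (7), $R(x)$ enters the likelihood only through the factor $\prod_r\exp(-\tau_r\lambda_r(R(x))/N)$. Apply Bayes' rule to the uniform prior. ∎

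Call a view *live* if it has no $\bot$ and $\sum_r\tau_r\le N$. Since $0\le\lambda_r\le1/3$, a live view has $e^{-1/3}\le\nu\le e^{1/3}$.

Consider an inverse query at a live view. Let $\nu_x$ be the point mass at $z_x$ for pending $x$, and $\nu/N$ for fresh $x$. Define
$$\tilde h=\sum_{x\notin X}\nu_x,\qquad\Lambda=\langle\tilde h\lambda\rangle,\qquad\ell=\lambda/\Lambda,\qquad Q(x,z)=\nu_x(z)\,\ell(z)/N.$$
Then $Q$ is a probability distribution. The bounds on $\lambda$, $\nu$ and $M$ give $1/6\le\Lambda\le1/3$.

Put $\psi(x,z)=\lambda(z)-\sum_{z'}\nu_x(z')\lambda(z')$. Given the view and $R(x)=z$, the sum in (7) has mean $N\Lambda+\psi(x,z)$. By Jensen's inequality, the ideal probability density of $(x,z,\tau)$ is at least
$$Q(x,z)\cdot\Lambda e^{-\Lambda\tau}\cdot e^{-\tau\psi(x,z)/N}. \tag{8}$$

### 7.3 Soundness

The quantities $b,\lambda,\nu,\Lambda$ are explicit functions of the view, so they also make sense in the real world. We give each real inverse query a clock, drawn from the exponential distribution of rate $\Lambda$ with independent randomness. This reveals nothing further about the permutations, so Section 7.1 still applies. We stop both games at the first view that is not live.

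Our invariant concerns the difference $\zeta=\rho-\nu$ between the two laws of a fresh value. The error charged to a query is measured by
$$\gamma=\sqrt D\,\sigma+\|\zeta\|_2.$$
Note that $1/N\le\eta\le\sigma\le\gamma$. All expectations over views below are in the real world.

**Lemma 7.4 (Step Lemma).** *At every live real view $V$ with fewer than $q$ queries:*

*(a) The divergence of the real law of the next answer (with its clock, if any) from the ideal law is $O(\gamma^2+q/N^2)$.*

*(b) $\|\mathbb E[\zeta'-\zeta\mid V]\|_2\lesssim\gamma/N$ and $\mathbb E[\|\zeta'-\zeta\|_2^2\mid V]\lesssim\eta^2$.*

*Proof.* Both $\rho$ and $\nu$ are $\Theta(1)$ everywhere.

*Construction and forward queries.* A construction answer has density $\rho$ in the real world and $\nu$ in the ideal world. Hence $\chi^2\lesssim\|\zeta\|_2^2$.

For a forward query, the two densities are given by Lemma 7.1 and (3). They have the same support and are $\Theta(1)$ on it. By Lemmas 5.2 and 7.2, they differ by $O(\sigma)$ in $2$-norm. Hence $\chi^2\lesssim\sigma^2$.

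In both cases $\nu'=\nu$. The tower property, applied to a point that stays fresh, gives $\mathbb E[\rho'\mid V]=\rho$. With Lemma 7.1 this proves (b).

*Inverse queries: the answer.* By symmetry, take the query to be $(0,y)$. Put
$$m_a(z)=a_1(y+z)/c_a(z),\qquad m_b(z)=b_1(y+z)/c_b(z),\qquad p=a_0(y)\,m_a.$$
The functions $m_a,m_b,p,\ell$ vanish on $y+Y_1$ and are $\Theta(1)$ elsewhere. Lemmas 5.2 and 7.2 give $\|m_a-m_b\|_2\lesssim\sigma$. By (4), $\ell=Km_b$ for a scalar $K=\Theta(1)$. By Lemma 7.1, the real answer has law
$$P(x,z)\approx\mu_x(z)\,p(z)/N.$$

Summing $P$ and $Q$ gives $a_0(y)\langle hm_a\rangle\approx1$ and $K\langle\tilde hm_b\rangle=1$. We have $h-\tilde h=(M/N)\zeta$. Also $0\le h\lesssim D$ and $\langle h\rangle\le1$, so $\|h\|_2\lesssim\sqrt D$. Therefore
$$|\langle hm_a\rangle-\langle\tilde hm_b\rangle|\le\|h\|_2\|m_a-m_b\|_2+\|\zeta\|_2\|m_b\|_2\lesssim\gamma.$$
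It follows that $|a_0(y)-K|\lesssim\gamma$, and so $|p-\ell|\lesssim\gamma+|m_a-m_b|$ pointwise. Thus
$$\|p-\ell\|_2^2\lesssim\gamma^2,\qquad\langle h\,(p-\ell)^2\rangle\lesssim\gamma^2+D\sigma^2\lesssim\gamma^2. \tag{9}$$

The laws $P$ and $Q$ have the same support. In $\chi^2(P\|Q)$, the pending points contribute $O(\eta^2+\langle h(p-\ell)^2\rangle)$. The fresh points contribute $O(\eta^2+\|\zeta\|_2^2+\|p-\ell\|_2^2)$. By (9), $\chi^2(P\|Q)\lesssim\gamma^2$.

*Inverse queries: the clock.* The real probability density of $(x,z,\tau)$ is $P(x,z)\,\Lambda e^{-\Lambda\tau}$. By (8), the divergence in (a) is at most
$$\chi^2(P\|Q)+\frac{\mathbb E_P[\psi]}{\Lambda N}.$$
Since $|\psi|\le1$, Pinsker's inequality gives $|\mathbb E_P[\psi]-\mathbb E_Q[\psi]|\lesssim\gamma$. Pending points contribute nothing to $\mathbb E_Q[\psi]$. Using $\lambda=\Lambda Km_b$, and then (2) and (5), we get
$$\mathbb E_Q[\psi]=\frac M{\Lambda N}\operatorname{Var}_\nu(\lambda)\lesssim\|m_b-1\|_2^2\lesssim\sigma^2+\|m_a-1\|_2^2\lesssim\sigma^2+\frac qN.$$
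The divergence is therefore $O\big(\gamma^2+(\gamma+\sigma^2+q/N)/N\big)$. As $1/N\le\gamma$, this proves (a).

*Inverse queries: the invariant.* Fix a fresh point $x$, and let $A$ be the event that the query returns $x$. Outside $A$ the point stays fresh, so
$$\rho(z)=N\,P(x,z)+\mathbb E[\mathbf 1_{A^c}\,\rho'(z)\mid V].$$
Here $NP(x,z)\approx\rho(z)p(z)/N$ and $\Pr[A\mid V]\approx\langle\rho p\rangle/N$. Also $\rho'=\rho+O(\eta)$. Hence, pointwise,
$$\mathbb E[\rho'\mid V]-\rho=-\frac\rho N\big(p-\langle\rho p\rangle\big)+O(\eta/N). \tag{10}$$

For the ideal urn, put $\nu^{(s)}=\nu e^{-s\lambda}/\langle\nu e^{-s\lambda}\rangle$, so that $\nu'=\nu^{(\tau/N)}$. Its derivative in $s$ is $-\nu^{(s)}(\lambda-\langle\nu^{(s)}\lambda\rangle)$. Its first two derivatives are uniformly $O(e^s)$ for $s\ge0$. The clock has mean $1/\Lambda$ and satisfies $\mathbb E[(\tau/N)^2e^{2\tau/N}\mid V]\lesssim N^{-2}$. Taylor's theorem gives $\mathbb E[\|\nu'-\nu\|_\infty^2\mid V]\lesssim N^{-2}$ and
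$$\mathbb E[\nu'\mid V]-\nu=-\frac\nu N\big(\ell-\langle\nu\ell\rangle\big)+O(N^{-2}). \tag{11}$$

Subtracting (11) from (10) and using (9) gives the first bound in (b). The second follows from the bounds on $\rho'-\rho$ and $\nu'-\nu$. ∎

*Proof of Theorem 5.1.* Let $\mathcal L_s$ be the event that the game reaches a live view after $s$ queries, and put $\Delta_s=\mathbb E[\mathbf 1_{\mathcal L_s}\|\zeta_s\|_2^2]$. Initially $\rho=\nu=1$, so $\Delta_0=0$.

At a live view, expand the square and apply Lemma 7.4(b) with $\|\zeta\|_2\le\gamma$. This gives
$$\mathbb E[\|\zeta'\|_2^2\mid V]\le\|\zeta\|_2^2+O(\gamma^2/N+\eta^2).$$
By Lemma 7.2, $\mathbb E[\mathbf 1_{\mathcal L_s}\gamma_s^2]\lesssim\Delta_s+n^2q/N^2$. Since $\mathcal L_{s+1}\subseteq\mathcal L_s$ and $q\le N$,
$$\Delta_{s+1}\le\big(1+O(1/N)\big)\Delta_s+O(n^2/N^2).$$
Hence $\Delta_s\lesssim n^2q/N^2$ for all $s\le q$.

By the chain rule and Lemma 7.4(a), the stopped real and ideal views satisfy
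$$\mathrm{KL}\lesssim\sum_{s<q}\Big(\mathbb E[\mathbf 1_{\mathcal L_s}\gamma_s^2]+\frac q{N^2}\Big)\lesssim\frac{n^2q^2}{N^2}.$$
Their total variation distance $\mathrm{TV}$ is therefore $O(nq/N)$.

The real world never answers $\bot$, and each of its clocks has conditional mean at most $6$. By Markov's inequality, it reaches a view that is not live with probability at most $6q/N$. The ideal world does so with probability at most $6q/N+\mathrm{TV}$. In all other cases the stopped view determines the distinguisher's output. Restoring the caps, the advantage is at most
$$2\,\mathrm{TV}+6q/N+3q/N=O(nq/N).\qquad∎$$

## 8 Related Work

**Sums of Public Permutations.** The closest work is that of Gunsing et al. [GBJMS23], which corrects the line of results [MPN10, MP15, BN18] described in Section 1. The table of triples and the use of rejection sampling come from that line. Gunsing et al. identified the bias in unseen oracle values as an obstacle at $2^{3n/4}$ queries, and Lemmas 7.3 and 7.4 track this bias. Their $2^{5n/6}$-query attack concerns the earlier simulator, which does not weight its choices. Lee [Lee17] stated $(k-1)n/k$-bit security for sums of an even number $k$ of permutations. Corollary 6.1 exceeds this for every fixed $k$ and large $n$.

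**Sums of Secret Permutations.** The construction goes back to Bellare, Krovetz and Rogaway [BKR98]. It has been analyzed by counting [Pat08], by the $\chi^2$ method [DHT17], and by Fourier analysis [Ebe17, Din24], recently also against quantum queries [BGGJ26, CHJ26]. Our summation of per-query divergences is the method of [DHT17]. In these works the adversary cannot query the individual permutations.

**Delayed Sampling and Urns.** Elton [LAHTB26] supplied the organizing idea: keep hidden choices unresolved across calls to an adversary, and maintain an invariant on their distribution. Our expected per-query charge plays the role of the error credits that Elton inherits from Eris [AHM+24]. Elton's authors name non-uniform urns as future work, but they do not consider indifferentiability.

**Probabilistic Techniques.** Several of our tools adapt classical ones. The balance equation is a three-marginal form of matrix scaling [Sin64]. Lemma 5.3 is a correlation-decay argument of the kind used for matchings [BGKNT07]. Decoupling an urn process with exponential clocks goes back to Athreya and Karlin [AK68]. The procedure `Coin` combines Bernoulli factories [KO94] with branching representations of nonlinear equations [McK75].

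## 9 Conclusion

We proved that the sum of two public permutations is indifferentiable from a random function up to $\Omega(2^n/n)$ queries, using a simulator of constant expected cost. The proof describes the unseen values of each world by urns and shows that their laws evolve together.

The result has limitations. A factor of $O(n)$ separates our query threshold from the $2^n$-query attack. The constant $C$ is large and unoptimized, so concrete block sizes would need a sharper calculation. The proof covers classical queries only and has not been mechanized. Mechanizing it in a logic such as Elton would require rules for weighted and coupled urns, for which Lemmas 5.3 and 7.3 are natural starting points.
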